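\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\n}{\mathbf n}
\newcommand{\m}{\mathbf m}
\newcommand{\g}{\mathfrak g}
\newcommand{\Diff}{\mathrm{Diff}}

\title[Rank-one factors on infranilmanifolds]{Smoothness and stability of rank-one factors for Anosov $\ZZ^k$-actions on infranilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

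\begin{document}

\begin{abstract}
Let $M$ be homeomorphic to an infranilmanifold, as is every manifold known to carry an Anosov diffeomorphism. We prove that a $C^\infty$ Anosov $\ZZ^k$-action on $M$ has a $C^\infty$ rank-one factor as soon as it has a continuous one. Hence having a smooth rank-one factor is a $C^1$-open and $C^1$-closed property, with no hypothesis on the fibers. More precisely, up to finite covers and finite index, the action fibers smoothly over the product of its maximal rank-one factors, and the Franks--Manning conjugacy is smooth along the fibers. We also show that every element with hyperbolic linearization is Anosov.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An action $\alpha:\ZZ^k\to\Diff^\infty(M)$ on a closed connected manifold is \emph{Anosov} if, for one of its elements, $TM$ is the sum of a uniformly contracted and a uniformly expanded invariant subbundle. All known examples live on manifolds homeomorphic to infranilmanifolds, and a conjecture going back to Anosov and Smale predicts that there are no others. On such a manifold, $\alpha$ is H\"older conjugate to an affine action, its \emph{linearization} \cite{Fr,Ma,Wa}. If $k\ge2$ and the linearization has no rank-one factor, the conjugacy is smooth. This is the theorem of Rodriguez Hertz and Wang \cite{RW}, which followed \cite{KS,FKS}.

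If the linearization does have a rank-one factor, the conjugacy turns it into a factor of $\alpha$ which is a priori only H\"older. Damjanovi\'c and Zhang \cite{DZ} raised the following problem.

\begin{question}\label{q}
If an Anosov $\ZZ^k$-action has a smooth rank-one factor, does every $C^1$-close smooth action have one?
\end{question}

They proved that the answer is yes when the factor is a fiber bundle and some element fixes the base and is Anosov on the fibers. They also singled out a shear action on $\TT^4$ for which the problem stayed open \cite[Question 2]{DZ}. For $\RR^k$-actions the answer is no, by work of Vinhage \cite{Vi}.

We answer Question~\ref{q} affirmatively on every manifold homeomorphic to an infranilmanifold. We need no assumption on the fibers, and we replace $C^1$-closeness by topological conjugacy (Theorems~\ref{A} and~\ref{B}). This settles the shear example. It also leads to a structure theorem for all Anosov $\ZZ^k$-actions on these manifolds (Theorem~\ref{C}). Along the way we show that one Anosov element forces all the expected ones (Theorem~\ref{D}).

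The main tool is an a priori estimate of Lasota--Yorke type (Lemma~\ref{apriori}). It shows that an equivariant, equicontinuous family of maps between stable leaves is uniformly smooth once it is smooth on periodic leaves. Normal forms are then needed only at periodic points, where they always exist, so no narrow band condition enters. A related spreading of smoothness is known for surface diffeomorphisms \cite{FP}.

Several other ideas are borrowed. Crossing a Weyl chamber wall by proving that a slow projection is regular is the strategy of \cite{RW}, where it is carried out by exponential mixing. Obtaining smooth translations of leaves as limits, and then applying Montgomery's theorem, goes back to \cite{KS}; holonomies are used for this purpose in \cite{EF}. Unipotent elements are treated by the polynomial shearing argument of Margulis and Ratner.

\section{Formulation of the results}

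Throughout, $k\ge 2$, smooth means $C^\infty$, and $M$ is a closed connected smooth manifold homeomorphic to an infranilmanifold. We use the definition of factor from \cite{DZ}.

\begin{definition}
The action $\alpha$ has a \emph{smooth rank-one factor} if the following holds after passing to a finite-index subgroup and lifting to a finite cover. There are a smooth submersion $\pi:M\to N$ with $\dim N\ge1$, a map $\bar f\in\Diff^\infty(N)$ and an epimorphism $\sigma:\ZZ^k\to\ZZ$ such that $\pi\circ\alpha(\n)=\bar f^{\sigma(\n)}\circ\pi$ for all $\n$.
\end{definition}

Let $\alpha$ be a smooth Anosov action on $M$. After passing to a finite cover and a finite-index subgroup, there are a nilmanifold $G/\Gamma$, an action $\rho$ on it by automorphisms, and a bi-H\"older homeomorphism
\[
h:G/\Gamma\to M,\qquad h\circ\rho(\n)=\alpha(\n)\circ h .
\]
This is the Franks--Manning--Walters theorem, which allows exotic smooth structures; see \cite[Sections 1 and 3.1]{FKS}. When this reduction has been made, we call $\alpha$ \emph{linearized}.

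For a subgroup $K\le\ZZ^k$, consider the connected, normal, rational, $\rho(K)$-invariant subgroups $H\le G$ such that $K$ acts on $G/H$ through a finite group. This family is closed under intersection. Let $H_K$ be its smallest member. It is $\rho$-invariant and depends only on the commensurability classes of $K$ and $\Gamma$.

\subsection{Stability of rank-one factors}

\begin{mainthm}\label{A}
For a smooth Anosov $\ZZ^k$-action $\alpha$ on $M$, the following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $\alpha$ has a smooth rank-one factor.
\item Some subgroup of rank $k-1$ lifts to a connected finite cover of $M$ and has a nonconstant continuous invariant function there.
\item $H_K\ne G$ for some subgroup $K$ of rank $k-1$.
\end{enumerate}
Consequently, among smooth Anosov $\ZZ^k$-actions on $M$, property {\upshape(i)} is invariant under topological conjugacy, and it is open and closed in the $C^1$ topology.
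\end{mainthm}

The next theorem identifies the factor that persists. It holds for subgroups of any rank.

\begin{mainthm}\label{B}
Let $\alpha$ be linearized and let $K\le\ZZ^k$. The images under $h$ of the $H_K$-orbits are the fibers of a smooth fiber bundle $\pi_K:M\to N_K$. The action descends to a smooth Anosov action on $N_K$, in which $K$ acts through a finite group. Every continuous $K$-invariant function on $M$ factors through $\pi_K$.
\end{mainthm}

For the fiberwise Anosov factors of \cite{DZ} and $K=\ker\sigma$, the fibers are those of $\pi_K$, because an Anosov diffeomorphism of a connected manifold has only constant continuous invariant functions. Rank-one factors smaller than $\pi_K$ can be destroyed by perturbation; see Section~\ref{examples}.

\subsection{The structure of the action}

Let $K_1,\dots,K_l$ be the primitive subgroups of rank $k-1$ with $H_{K_i}\neq G$. There are finitely many, since each spans a Lyapunov hyperplane of $\rho$. Put $R=\bigcap_iH_{K_i}$, with $R=G$ if $l=0$.

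\begin{mainthm}\label{C}
Let $\alpha$ be linearized.
\begin{enumerate}[\upshape(1)]
\item The map $(\pi_{K_1},\dots,\pi_{K_l}):M\to N_{K_1}\times\dots\times N_{K_l}$ is a smooth fiber bundle. The components of its fibers are the images under $h$ of the $R$-orbits.
\item The restriction of $h$ to each $R$-orbit is a smooth embedding.
\end{enumerate}
\end{mainthm}

The case $l=0$ is the theorem of \cite{RW}, which our proof does not use. A structure theorem of this kind for Cartan actions is due to Spatzier and Vinhage \cite{SV}. According to \cite{DZ}, smoothness of $h$ transverse to a factor is obtained in forthcoming work under strong mixing assumptions, which exclude product actions.

Theorems~\ref{A} and~\ref{C} give the Katok--Spatzier conjecture on $M$ in the form stated in \cite{DZ}, where only \emph{smooth} factors are excluded.

\begin{corollary}
A smooth Anosov $\ZZ^k$-action on $M$ without smooth rank-one factors is smoothly conjugate to its linearization.
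\end{corollary}

\begin{mainthm}\label{D}
Let $\alpha$ be linearized. If $\rho(\n)$ is hyperbolic, then $\alpha(\n)$ is Anosov.
\end{mainthm}

This was known in the absence of rank-one factors \cite{RW}. It confirms on $M$ the suggestion in \cite[Section 2.4, C]{Sp} that one Anosov element of a $\ZZ^k$-action forces many. The commuting Anosov element is essential: a diffeomorphism H\"older conjugate to an Anosov one need not be Anosov \cite{Go}.

\subsection{What remains open}
We do not answer Question~\ref{q} on manifolds that are not homeomorphic to infranilmanifolds. If such a manifold carries an Anosov action, the theorem of \cite{DZ} applies to it and ours do not. By Theorem~\ref{A}, a negative answer to Question~\ref{q} would disprove the Anosov--Smale conjecture.

\section{Preliminaries}

From now on $\alpha$ is linearized, and we identify $G/\Gamma$ with $M$ as a topological space through $h$. Thus $G$ acts continuously on $M$. Writing $\n x=\alpha(\n)x$, we have $\n(wx)=\rho(\n)(w)\,\n x$ for $w\in G$. Smoothness on $M$ always refers to the structure in which $\alpha$ is smooth. A point is \emph{periodic} if its $\ZZ^k$-orbit is finite. Rational points are periodic and dense. Polynomials on $G$ and its connected subgroups are taken in exponential coordinates.

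\subsection{Lyapunov subgroups}\label{lyap}
Write $\g=\bigoplus\g_\chi$, where the $\chi$ are linear functionals on $\RR^k$ and the eigenvalues of $\rho(\n)$ on $\g_\chi$ have modulus $e^{\chi(\n)}$. The \emph{chambers} are the components of $\RR^k\setminus\bigcup\ker\chi$. For $b\in\RR^k$, let $G^s_b$ be the subgroup with Lie algebra $\bigoplus_{\chi(b)<0}\g_\chi$, and let $G^u_b=G^s_{-b}$. If $\alpha(a)$ is Anosov, then $a$ lies in a chamber, $G^s_a$ acts freely on $M$, and its orbits are the stable leaves of $\alpha(a)$.

If $b$ is in the closure of the chamber of $a$, then
\begin{equation}\label{split}
G^s_a=V\ltimes G^s_b,\qquad \operatorname{Lie}V=\bigoplus_{\chi(a)<0=\chi(b)}\g_\chi .
\end{equation}
The projection $\Pi:G^s_a\to V$ is a homomorphism commuting with $\rho$.

The \emph{rational hull} of a connected subgroup is the smallest connected rational subgroup containing it. The hull of a normal subgroup is normal. The groups $G^s_b$ and $G^u_b$ generate a normal subgroup, whose hull we denote by $H^0_b$.

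We say that $b$ is \emph{adapted} to $K$ if $\chi(b)=0$ exactly when $\chi|_K=0$. Every finite-index subgroup of $K$ contains such a $b$. If $b$ is adapted, then $H^0_b\subset H_K$, and by Kronecker's theorem the eigenvalues of $\rho(K)$ on $G/H^0_b$ are roots of unity. Fix $q_0\geq 1$ such that the eigenvalues of all the $\rho(q_0\n)$ generate a torsion-free group, and put $K^\circ=q_0K$. Then $K^\circ$ acts unipotently on $G/H^0_b$.

\subsection{Normal forms and regularity}
We use three classical results.
\begin{itemize}
\item \emph{Normal forms} (\cite{GK}; \cite[Theorem 4.3, Corollary 4.4, Remark 4.5]{Ka} with base a point). The stable manifold of a hyperbolic fixed point has a global smooth chart $\theta$, centered at that point, in which all smooth diffeomorphisms that fix the point and commute with the map are polynomials of bounded degree.
\item \emph{Journ\'e's lemma} \cite{Jo}. A function that is uniformly smooth along two complementary transverse foliations with uniformly smooth leaves is smooth.
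\item \emph{Montgomery's theorem} \cite[Chapter V]{MZ}. A continuous action of a Lie group by smooth diffeomorphisms is smooth.
\end{itemize}

Let $\alpha(a)$ be Anosov, and let $p$ be periodic with stabilizer $\Lambda_p$. Take the chart $\theta$ on $G^s_ap$. The components of the maps $\theta\circ\alpha(\n)$, $\n\in\Lambda_p$, span a finite-dimensional invariant space of smooth functions. Evaluating a basis at $vp$ defines a map $\Theta_p:G^s_a\to\RR^m$ and a linear representation $\tau$ of $\Lambda_p$ with
\begin{equation}\label{equiv}
\Theta_p(e)=0,\qquad \Theta_p\circ\rho(\n)=\tau(\n)\,\Theta_p\quad(\n\in\Lambda_p).
\end{equation}
The map $\Theta_p$ is locally H\"older and its image spans $\RR^m$. The map $vp\mapsto\Theta_p(v)$ is smooth on the leaf, and it has a smooth left inverse defined on $\RR^m$. We make one choice on each periodic orbit and transport it. Then $\Theta_{\n p}\circ\rho(\n)$ and $\Theta_p$ differ by a linear isomorphism for every $\n\in\ZZ^k$.

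\begin{lemma}\label{scaling}
Let $Z$ and $Y$ be connected $\rho$-invariant subgroups of $G^s_a$. Suppose that the maps $Z\ni z\mapsto\Theta_p(zu)$, $u\in Y$, are smooth, with derivatives locally bounded in $(z,u)$. Then they are polynomials of bounded degree.
\end{lemma}

\begin{proof}
Choose $q\geq1$ with $qa\in\Lambda_p$ and put $B=\rho(qa)$. Then
$\Theta_p(zu)=\tau(qa)^{-n}\Theta_p(B^nz\,B^nu)$.
So the $r$-th derivative in $z$ is $O(\|\tau(qa)^{-n}\|\,\|B^n|_{\operatorname{Lie}Z}\|^r)$ as $n\to\infty$. This tends to $0$ once $r$ is large, independently of $u$.
\end{proof}

\subsection{Shearing}
A \emph{polynomial curve} is a polynomial map $\gamma$ from $\RR$ to a simply connected nilpotent group with $\gamma(0)=e$. If $Z$ is a connected subgroup of such a group $V$, Malcev coordinates give a polynomial map $\varsigma:V\to V$ which is constant on each coset $Zv$ and satisfies $\varsigma(v)\in Zv$ and $\varsigma(e)=e$; see \cite[Section 1.2]{CG}.

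\begin{lemma}\label{shear}
Let $U\subset Z\subset V$ be connected subgroups with $U$ normal in $V$. Let $L\in\operatorname{Aut}(V)$ preserve $U$ and $Z$ and be unipotent on $V/U$. Suppose that $L(v)\notin Zv$ for some $v$. Then there are $v_j\to e$, $t_j\to\infty$ and a polynomial curve $\gamma$ not contained in $Z$ such that
\[
\varsigma(L^{n_j}v_j)\to\gamma(s)\qquad\text{whenever } n_j\in\ZZ \text{ and } n_j/t_j\to s .
\]
\end{lemma}

\begin{proof}
Since $\varsigma$ factors through $V/U$, we have $\varsigma(L^nv)=c(n,v)$ for a polynomial map $c:\RR\times V\to V$ with $c(\cdot,e)=e$. The condition $c(1,v)\ne c(0,v)$ is Zariski open and nonempty, so it holds along a sequence $v_j\to e$. Choose $t_j$ with $\max_{|t|\le t_j}|\log c(t,v_j)|=1$. Then $t_j\to\infty$. Along a subsequence, the polynomials $s\mapsto c(t_js,v_j)$ converge to a nonconstant polynomial curve $\gamma$. As $\varsigma\circ\gamma=\gamma$ and $\varsigma(Z)=\{e\}$, this curve is not contained in $Z$.
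\end{proof}

For a closed equivalence relation $\sim$ on $M$, let $G_\sim$ be the identity component of the closed subgroup $\{w\in G: wx\sim x\text{ for all }x\}$. The next lemma is a form of the Mautner phenomenon.

\begin{lemma}\label{mautner}
The group $G_\sim$ is rational. If $\n x\sim x$ for all $x$ and all $\n$ in a finite-index subgroup $K'$ of $K$, then $H_K\subset G_\sim$.
\end{lemma}

\begin{proof}
Let $H$ be the hull of $G_\sim$. The closure of the orbit of a rational point $x$ under a connected subgroup is its orbit under the hull; this is classical, and a special case of \cite{Ra}. So $wx\sim x$ for $w\in H$ and rational $x$, hence for all $x$. Thus $G_\sim=H$.

For the second claim we may assume $K'\subset K^\circ$. Note that $\rho(K')$ preserves $G_\sim$. Suppose that $v_j\to e$, $\n_j\in K'$, $z_j\in G_\sim$ and $z_j\rho(\n_j)(v_j)\to w$. Put $y_j=\alpha(-\n_j)x$. Then
\[
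z_j\rho(\n_j)(v_j)x\sim v_jy_j\qquad\text{and}\qquad y_j\sim x .
\]
Passing to a limit point of $(y_j)$ gives $wx\sim x$.

Take $b\in K'$ adapted to $K$. The observation shows that $G^s_b,G^u_b\subset G_\sim$, so $H^0_b\subset G_\sim$. Now apply Lemma~\ref{shear} to $H^0_b\subset G_\sim\subset G$ and $L\in\rho(K')$. By the observation, the limit curve would lie in $G_\sim$. Hence $L(v)v^{-1}\in G_\sim$ for all $v\in G$ and $L\in\rho(K')$. These elements generate a connected normal $\rho$-invariant subgroup, modulo which $K'$ acts trivially. Its hull contains $H_K$ and is contained in $G_\sim$.
\end{proof}

\section{Proofs}

\subsection{From periodic leaves to all leaves}
We embed $M$ in a Euclidean space and measure derivatives of maps into $M$ there. Let $\mathbb B$ be the closed unit ball of $\RR^d$.

\begin{lemma}\label{apriori}
Let $f\in\Diff^\infty(M)$ and $0<\lambda<1$. For $n\ge0$, let $\Phi_n:\mathbb B\to M$ and $F_n:\mathbb B\to\mathbb B$ be smooth maps with
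\[
f\circ\Phi_n=\Phi_{n+1}\circ F_n,\qquad F_n(0)=0,\qquad\|DF_n\|\le\lambda,\qquad \|F_n\|_{C^r}\le b_r\quad(r\geq1).
\]
Suppose that the $\Phi_n$ have a common modulus of continuity $\omega$, and that $\sup_n\|\Phi_n\|_{C^r}<\infty$ for every $r$. Then $\sup_n\|\Phi_n\|_{C^r}\le C_r$, where the constants $C_r$ depend only on $d$, $f$, $\lambda$, $(b_r)$ and $\omega$.
\end{lemma}

\begin{proof}
Extend $f^{-1}$ to a compactly supported smooth map $J$ of the ambient space, so that $\Phi_n=J\circ\Phi_{n+1}\circ F_n$. By interpolation, it suffices to bound $X=\sup_n\|D^r\Phi_n\|_{C^0}$ for all $r\geq2$ with $\lambda^r\|DJ\|_{C^0}\le1/2$.

Let $\xi\in\lambda\mathbb B$, $0<t\le1-\lambda$ and $1\le m<r$. Taylor's formula on the ball of radius $t$ about $\xi$, together with the equivalence of norms on polynomials of degree less than $r$, gives
\[
\|D^m\Phi_n(\xi)\|\le C\bigl(\omega(t)t^{-m}+Xt^{r-m}\bigr).
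\]
For $t=\eta X^{-1/r}$, the right side is $C\bigl(\omega(\eta X^{-1/r})\eta^{-m}+\eta^{r-m}\bigr)X^{m/r}$. Choose first $\eta$ small and then $X$ large. For every $\varepsilon\in(0,1)$ we obtain $X_\varepsilon\ge1$, depending only on $r$, $\varepsilon$ and the listed data, such that if $X\ge X_\varepsilon$, then
\[
\|D^m\Phi_n\|\le\varepsilon X^{m/r}\quad\text{on }\lambda\mathbb B,\qquad 1\le m<r .
\]

By the chain rule, $D^r\Phi_n$ is the sum of $DJ\cdot D^r\Phi_{n+1}(DF_n,\dots,DF_n)$ and finitely many other terms. Each of these is bounded by a constant times a nonempty product $\prod_i\|D^{m_i}\Phi_{n+1}\|$, evaluated in $\lambda\mathbb B$, with $1\le m_i<r$ and $\sum m_i\le r$. So $X\ge X_\varepsilon$ implies $X\le X/2+C'\varepsilon X$. Since $X$ is finite, this is impossible for $\varepsilon<1/(2C')$.
\end{proof}

Let $f=\alpha(a)$ be Anosov. Call a connected $\rho$-invariant subgroup $Q\subset G^s_a$ \emph{regular} if its orbits are smooth submanifolds whose plaques vary continuously in the $C^\infty$ topology. We then write $E^Q$ for their tangent bundle. The group $G^s_a$ itself is regular. A family of maps $Qx_i\to M$ is \emph{uniformly smooth} if, on leafwise balls of some fixed radius about the points $x_i$, the maps are smooth and their derivatives of each order are bounded independently of $i$.

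For a regular $Q$ and a continuous homomorphism $\varphi:Q\to G$ commuting with $\rho$, define
\[
\Phi^\varphi_{x,y}:Qx\to M,\qquad vx\mapsto\varphi(v)y .
\]
These maps satisfy
\begin{equation}\label{inter}
\alpha(\n)\circ\Phi^\varphi_{x,y}=\Phi^\varphi_{\n x,\n y}\circ\alpha(\n).
\end{equation}
We call $(x,y)$ \emph{$\varphi$-tame} if the family $\Phi^\varphi_{f^nx,f^ny}$, $n\ge0$, is uniformly smooth.

\begin{proposition}\label{tame}
The set of $\varphi$-tame pairs is closed and $\alpha$-invariant. It does not depend on the choice of the Anosov element $a$ with $Q\subset G^s_a$. On this set, $\Phi^\varphi_{x,y}$ is smooth on all of $Qx$ and depends continuously on $(x,y)$ in the $C^\infty$ topology. These maps are uniformly smooth, with bounds that depend on $\varphi$ only through an upper bound for $\|d\varphi\|$.

In particular, if $\Phi^\varphi_{p,p}$ is smooth for every periodic $p$, then every pair $(x,x)$ is $\varphi$-tame.
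\end{proposition}

\begin{proof}
Take a metric adapted to $f$. Fix $\delta$ so small that $f$ is a uniform contraction in leafwise exponential charts of radius $\delta$. Let $(x,y)$ be tame. By \eqref{inter} for a large multiple of $a$, the map $\Phi^\varphi_{x,y}$ is smooth on the whole leaf, and the maps $\Phi^\varphi_{f^nx,f^ny}$ have bounded derivatives on the balls of radius $\delta$.

Since $G$ acts continuously on the compact space $M$, these maps have a modulus of continuity depending only on a bound for $\|d\varphi\|$. Lemma~\ref{apriori} therefore bounds their derivatives independently of $(x,y)$. They depend continuously on $(x,y)$ in the $C^0$ topology, so the Arzel\`a--Ascoli theorem gives closedness and $C^\infty$ continuity.

Invariance follows from \eqref{inter}. Invariance and the uniform bounds show that a pair which is tame for $a$ is tame for any other choice. The last assertion holds because periodic points are dense.
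\end{proof}

\subsection{Proof of Theorem~\ref{D}}

\begin{proposition}\label{proj}
Let $\alpha(a)$ be Anosov and let $b$ lie in the closure of the chamber of $a$. In the notation of \eqref{split}, every pair $(x,x)$ is $\Pi$-tame. The groups $V$ and $G^s_b$ are regular, and $E^s_a=E^V\oplus E^{G^s_b}$.
\end{proposition}

\begin{proof}
Write $\Pi_x=\Phi^\Pi_{x,x}$. Fix a periodic point $p$. Decompose $\Theta_p=\sum_\nu\Theta^\nu$ according to the Lyapunov functionals $\nu$ of $\tau$. For $c\in\RR^k$, choose $\n_j\in\Lambda_p$ at bounded distance from $jc$. A nonzero vector in the $\nu$-space then has exponential growth rate $\nu(c)$ under $\tau(\n_j)$. We use \eqref{equiv} three times, with $\varepsilon>0$ small.

First let $c=b+\varepsilon a$. Then $\rho(\n_j)v\to e$ for all $v\in G^s_a$, so $\nu(c)\le0$ for all $\nu$. Hence $\nu(b)\le0$.

Next let $c=-b+\varepsilon a$. Then $\rho(\n_j)v\to e$ for $v\in V$. Hence $\Theta^\nu$ vanishes on $V$ whenever $\nu(b)<0$.

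Finally, let $c=b+\varepsilon a$ again, and write $v=w\Pi(v)$ with $w\in G^s_b$. The points $\rho(\n_j)v$ and $\rho(\n_j)\Pi(v)$ tend to $e$. They differ by $\rho(\n_j)w$, which decays at an exponential rate bounded away from zero as $\varepsilon\to0$. Since $\Theta_p$ is H\"older,
\[
\bigl|\tau(\n_j)\bigl(\Theta_p(v)-\Theta_p(\Pi v)\bigr)\bigr|=O(e^{-\kappa j})
\]
with $\kappa>0$ independent of $\varepsilon$. If $\nu(b)=0$, then $\nu(c)=\varepsilon\nu(a)>-\kappa$, and so $\Theta^\nu(v)=\Theta^\nu(\Pi v)$.

Altogether, $\Theta_p(\Pi v)=\sum_{\nu(b)=0}\Theta^\nu(v)$ is a linear function of $\Theta_p(v)$. Thus $\Pi_p$ is smooth. By Proposition~\ref{tame}, the maps $\Pi_x$ are smooth and vary continuously with $x\in M$ in the $C^\infty$ topology.

Each $\Pi_x$ is a retraction of $G^s_ax$ onto $Vx$. So $Vx$ is a smooth submanifold, $D_x\Pi_x$ is a projection onto its tangent space, and $\Pi_x:G^s_ax\to Vx$ is a submersion near $x$. Its fiber over $x$ is $G^s_bx$. The remaining claims follow from the implicit function theorem with parameters.
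\end{proof}

\begin{lemma}\label{contract}
If $Q$ is regular and $\rho(\n)$ contracts $Q$, then $D\alpha(\n)$ uniformly contracts $E^Q$.
\end{lemma}

\begin{proof}
Put $\varphi_j=\rho(j\n)|_Q$ for $j\ge0$; these have bounded differentials. The restriction of $\alpha(j\n)$ to $Qx$ is $\Phi^{\varphi_j}_{x,\alpha(j\n)x}$. This pair is tame, because $\alpha(j\n)$ is a smooth diffeomorphism of $M$ commuting with $f$. By Proposition~\ref{tame}, the restrictions are bounded in $C^2$ on balls of a fixed radius, uniformly in $j$ and $x$. The diameters of the images of these balls tend to $0$ uniformly. Interpolation gives $\sup_x\|D_x\alpha(j\n)|_{E^Q}\|\to0$.
\end{proof}

We now prove Theorem~\ref{D}. Suppose that $\alpha(a)$ is Anosov, and let $\n$ lie in the chamber of $a$ or in an adjacent one. Take $b=a$ in the first case, and take $b$ in the relative interior of the common wall in the second. Proposition~\ref{proj}, applied to $(a,b)$ and to $(-a,-b)$, splits $TM$ into four continuous invariant bundles, each tangent to a regular subgroup. Each of these subgroups is contracted by $\rho(\n)$ or by $\rho(-\n)$. By Lemma~\ref{contract}, $\alpha(\n)$ is Anosov. Any two chambers are joined by a chain of adjacent ones, so the theorem follows.\qed

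\subsection{Translations between neutral leaves}
Fix $b\in\RR^k$, and choose $a\in\ZZ^k$ in a chamber whose closure contains $b$. By Theorem~\ref{D}, $f=\alpha(a)$ is Anosov. Put $A=\rho(a)$, and let $V$ be the regular subgroup in \eqref{split}. Define
\[
T_{x,y}:Vx\to Vy,\qquad vx\mapsto vy .
\]
Write $x\approx y$ if both $(x,y)$ and $(y,x)$ are tame for the inclusion $V\to G$. Since $T_{x,z}=T_{y,z}\circ T_{x,y}$, Proposition~\ref{tame} shows that $\approx$ is a closed equivalence relation. The following is the main result of this subsection and the next.

\begin{proposition}\label{main}
If $b$ is adapted to $K$, then $H_K\subset G_\approx$.
\end{proposition}

The next three lemmas hold for every $b$.

\begin{lemma}\label{hyp}
$H^0_b\subset G_\approx$.
\end{lemma}

\begin{proof}
For $w\in G^s_b$ and $v\in V$ we have $\Pi_{wx}(vx)=\Pi(vw^{-1})wx=vwx$. So $T_{x,wx}$ is a restriction of $\Pi_{wx}$. Since $A^nw\to e$, Proposition~\ref{proj} shows that $(x,wx)$ is tame. The pair $(wx,x)$ has the same form, so $G^s_b\subset G_\approx$.

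Now choose $a'\in\ZZ^k$ in the chamber of $-b+\varepsilon a$, for small $\varepsilon>0$. Then $\alpha(a')$ is Anosov and $G^s_{a'}=V\ltimes G^u_b$. Tameness does not depend on the Anosov element, so the same argument gives $G^u_b\subset G_\approx$. Finally, $G_\approx$ is rational by Lemma~\ref{mautner}.
\end{proof}

Call a polynomial curve $\gamma$ in $V$ \emph{good} if $\Theta_p\circ\gamma$ is a polynomial for every periodic $p$. The set of good curves is $\rho$-invariant.

\begin{lemma}\label{mont}
Let $U$ be a connected $\rho$-invariant subgroup of $V\cap G_\approx$. For every $x$, the map $U\ni u\mapsto ux$ is a smooth immersion. The one-parameter subgroups of $U$ are good.
\end{lemma}

\begin{proof}
The smooth diffeomorphisms $T_{x,ux}:vx\mapsto vux$ define a continuous free right action of $U$ on $Vx$. By Montgomery's theorem the action is smooth, and its orbit maps are immersions because it is free. In particular, $\Theta_p|_U$ is smooth. It is a polynomial by Lemma~\ref{scaling} with $Y=\{e\}$.
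\end{proof}

\begin{lemma}\label{good}
Let $\gamma$ be good.
\begin{enumerate}[\upshape(1)]
\item The curves $s\mapsto\gamma(s)x$, $x\in M$, are uniformly smooth on $[-1,1]$.
\item For each periodic $p$, the maps $s\mapsto\Theta_p(\gamma(s)u)$, $u\in V$, are polynomials of bounded degree.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\lambda<1$ so close to $1$ that the curves $\gamma_n(s)=A^n\gamma(\lambda^{-n}s)$, $n\geq0$, have bounded coefficients. For periodic $p$, put $\Phi_n(s)=\gamma_n(s)f^np$. Then $f(\Phi_n(s))=\Phi_{n+1}(\lambda s)$, and on $[-1,1]$ the $\Phi_n$ have a modulus of continuity independent of $n$ and $p$.

If $na\in\Lambda_p$, then $\Theta_p(\gamma_n(s))=\tau(na)\Theta_p(\gamma(\lambda^{-n}s))$. These polynomials have a fixed degree and are uniformly bounded on $[-1,1]$, so they are bounded in every $C^r$ norm. Each remaining $\Phi_n$ is obtained from one with $na\in\Lambda_p$ by a bounded number of applications of $f^{-1}$. Hence $\sup_n\|\Phi_n\|_{C^r}<\infty$.

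Lemma~\ref{apriori} now gives bounds independent of $p$. By density of periodic points, the curves $s\mapsto\gamma_n(s)x$ are uniformly smooth on $[-1,1]$ for all $n\ge0$ and $x\in M$. This proves (1).

For (2), write
\[
\Theta_p(\gamma(s)u)=\tau(na)^{-1}\Theta_p\bigl(\gamma_n(\lambda^ns)A^nu\bigr),\qquad na\in\Lambda_p .
\]
The $r$-th derivative in $s$ is $O(\|\tau(na)^{-1}\|\lambda^{rn})$. This tends to $0$ once $r$ is large, independently of $u$.
\end{proof}

\subsection{The unipotent part}

\begin{lemma}\label{Z}
There is a connected $\rho$-invariant subgroup $Z\subset V$, containing all good curves, with the following property. For each periodic $p$, the maps $Z\ni z\mapsto\Theta_p(zu)$, $u\in V$, are polynomials of bounded degree.
\end{lemma}

\begin{proof}
Consider the products $\Xi(s)=\gamma_1(s_1)\cdots\gamma_r(s_r)$ of good curves. The Zariski closures of their images are irreducible. Fix $\Xi$ whose closure $Z$ has maximal dimension. Concatenating products shows that $Z$ contains all the other closures and that $ZZ\subset Z$. In particular, $Z$ is $\rho$-invariant. If $z\in Z$, then $Z$ contains all positive powers of $z$, and hence the one-parameter subgroup through $z$. So $Z$ is a connected subgroup. Since $\Xi$ has Zariski dense image, $\Xi:\RR^r\to Z$ is a submersion on some open box $I_1\times\dots\times I_r$.

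Fix $p$. Let $D$ bound the degrees in Lemma~\ref{good}(2) for $\gamma_1,\dots,\gamma_r$. Choose $\psi_i\in C_c^\infty(I_i)$ such that $\int P\psi_i=P(0)$ for all polynomials $P$ of degree at most $D$. Then $\Theta_p(u)=\int\Theta_p(\gamma_i(s)u)\psi_i(s)\,ds$ for all $u\in V$. Iterating gives
\[
\Theta_p(u)=\int\Theta_p(\Xi(s)u)\prod_i\psi_i(s_i)\,ds=\int_Z\Theta_p(zu)\Psi(z)\,dz ,
\]
where $\Psi\in C^\infty_c(Z)$ because $\Xi$ is a submersion on the box. Therefore
\[
\Theta_p(z_0u)=\int_Z\Theta_p(zu)\Psi(zz_0^{-1})\,dz
\]
is smooth in $z_0$, with derivatives locally bounded in $(z_0,u)$. Now apply Lemma~\ref{scaling}.
\end{proof}

Thus, for each periodic $p$, we can write
\begin{equation}\label{coeff}
\Theta_p(zu)=\sum_iP_i(z)\,c_i(u),\qquad z\in Z,\ u\in V .
\end{equation}
Here the $P_i$ are finitely many polynomials on $V$, and each $c_i$ is a linear combination of translates $\Theta_p(z\,\cdot)$. So the components of these translates span a finite-dimensional space $\mathcal E_p$ of functions on $V$. By \eqref{equiv}, this space is invariant under $\rho(\Lambda_p)$.

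Assume now that $b$ is adapted to $K$. Fix $\m\in K^\circ$ and put $L=\rho(\m)|_V$.

\begin{lemma}\label{trap}
$L(v)\in Zv$ for all $v\in V$.
\end{lemma}

\begin{proof}
Let $U=V\cap H^0_b$. By Lemmas~\ref{hyp} and~\ref{mont}, $U\subset Z$. Moreover, $L$ is unipotent on $V/U$. If the claim fails, Lemma~\ref{shear} provides $v_j$, $t_j$ and a curve $\gamma\not\subset Z$. We show that $\gamma$ is good, which is a contradiction.

Fix a periodic $p$, and choose $q\geq1$ with $q\m\in\Lambda_p$. By \eqref{coeff},
\[
\Theta_p(\varsigma(v))=\sum_iP_i\bigl(\varsigma(v)v^{-1}\bigr)c_i(v).
\]
The products of polynomials of bounded degree with elements of $\mathcal E_p$ span a finite-dimensional $L^q$-invariant space, which contains the components of $\Theta_p\circ\varsigma$. Hence all the sequences $F_j(n)=\Theta_p(\varsigma(L^{qn}v_j))$ satisfy one linear recurrence with constant coefficients.

Write its characteristic polynomial as $(X-1)^D\sum_i\beta_iX^i$, where $\beta=\sum_i\beta_i\ne0$. Then $\sum_i\beta_iF_j(n+i)$ is a polynomial in $n$ of degree less than $D$. If $qn_j/t_j\to s$, its value at $n_j$ tends to $\beta\,\Theta_p(\gamma(s))$. By Lagrange interpolation at $D$ distinct values of $s$, the map $\Theta_p\circ\gamma$ is a polynomial.
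\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
Fix a periodic $p$, and choose $q\geq1$ with $q\m\in\Lambda_p$. By Lemma~\ref{trap} and \eqref{coeff},
\begin{equation}\label{orbit}
\Theta_p(L^nv)=\sum_iP_i\bigl(L^n(v)v^{-1}\bigr)c_i(v),\qquad n\ge0 .
\end{equation}
The polynomials $w\mapsto P_i(wv^{-1})$ have degree at most some $D$ independent of $v$.

Let $L^*$ denote composition with $L$ on the polynomials of degree at most $D$. Its eigenvalues are products of eigenvalues of $L$, so they lie in a torsion-free group. Hence distinct eigenvalues have distinct $q$-th powers. By Hermite interpolation, $L^*=\sum_j\beta_j(L^*)^{qj}$ for finitely many real numbers $\beta_j$. Substituting into \eqref{orbit} gives
\[
\Theta_p(Lv)=\sum_j\beta_j\Theta_p(L^{qj}v)=\sum_j\beta_j\tau(q\m)^j\,\Theta_p(v).
\]
This is linear in $\Theta_p(v)$, so $\Phi^L_{p,p}$ is smooth. By Proposition~\ref{tame}, every pair $(x,x)$ is $L$-tame. The same holds for $L^{-1}$.

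Since $T_{x,\m x}=\alpha(\m)\circ\Phi^{L^{-1}}_{x,x}$, the pair $(x,\m x)$ is tame for the inclusion. Replacing $\m$ by $-\m$ and $x$ by $\m x$ gives the same for $(\m x,x)$. Thus $x\approx\m x$ for all $x\in M$ and $\m\in K^\circ$. Lemma~\ref{mautner} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}
Put $H=H_K$. Choose $b$ adapted to $K$, and $a$ as above. For $y\in Hx$, define
\[
T^s_{x,y}=T_{x,y}\circ\Pi_x:G^s_ax\to M,\qquad vx\mapsto\Pi(v)y .
\]
By Propositions~\ref{tame}, \ref{proj} and~\ref{main}, these maps are uniformly smooth and depend continuously on $(x,y)$. The pair $(-a,-b)$ gives analogous maps $T^u_{x,y}$ on unstable leaves.

\medskip\noindent\emph{Step 1: averaging preserves smoothness.}
Let $m_x$ be the $H$-invariant probability measure on the compact orbit $Hx$. For $\phi\in C^\infty(M)$, put $\bar\phi(x)=\int\phi\,dm_x$. Since $H$ is normal and contains $G^s_b$, for $v\in G^s_a$ the element $\Pi(v)$ maps $m_x$ to $m_{\Pi(v)x}=m_{vx}$. Hence
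\begin{equation}\label{avg}
\bar\phi(vx)=\int\phi\bigl(T^s_{x,y}(vx)\bigr)\,dm_x(y).
\end{equation}
So $\bar\phi$ is uniformly smooth along stable leaves, and likewise along unstable leaves. By Journ\'e's lemma, it is smooth.

\medskip\noindent\emph{Step 2: each orbit $Hx$ is a $C^1$ submanifold.}
Put $U=H\cap V$ and $H^s=H\cap G^s_a=U\ltimes G^s_b$. For $y\in Hx$ we have
\[
H^sy=\Pi_y^{-1}(Uy),\qquad Uy=T_{x,y}(Ux).
\]
By Lemma~\ref{mont}, the $H^s$-orbits in $Hx$ are therefore smooth submanifolds, varying continuously in the $C^1$ topology. Call their tangent spaces $F^s_y\subset E^s_a$. Define $H^u$ and $F^u_y\subset E^u_a$ in the same way. The space $F_y=F^s_y\oplus F^u_y$ has dimension $\dim H$.

Nearby points $y,y'\in Hx$ are joined by a short $H^s$-path followed by a short $H^u$-path. In a chart, this gives
\[
y'-y=\xi^s+\xi^u+o(|\xi^s|+|\xi^u|),\qquad \xi^s\in F^s_y,\ \xi^u\in F^u_y,
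\]
uniformly in $y$. By transversality, the secants of $Hx$ are uniformly asymptotic to $F$. So the linear projection to $F_y$ is injective on a neighborhood of $y$ in $Hx$, and it is open by invariance of domain. Thus $Hx$ is locally the graph of a $C^1$ map, with tangent bundle $F$.

\medskip\noindent\emph{Step 3: the averages have full rank.}
Suppose that $\xi=\xi^s+\xi^u\in E^s_a(x)\oplus E^u_a(x)$ is annihilated by every $d\bar\phi$. Define a continuous vector field along $Hx$ by
\[
\xi(y)=D_xT^s_{x,y}\,\xi^s+D_xT^u_{x,y}\,\xi^u .
\]
By \eqref{avg} and its unstable counterpart, $\int d\phi(\xi(y))\,dm_x(y)=0$ for all smooth $\phi$, and hence for all $\phi\in C^1(M)$. Take $\phi=\eta\psi$, where $\eta$ is an arbitrary smooth function and $\psi$ is a $C^1$ function vanishing on $Hx$. Since $m_x$ has full support in $Hx$, we get $d\psi(\xi(x))=0$. So $\xi(x)\in F_x$ by Step 2. Also, $\xi-\xi(x)\in E^{G^s_b}\oplus E^{G^u_b}\subset F_x$. Hence $\xi\in F_x$.

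\medskip
It follows that there are $\dim(G/H)$ averages with independent differentials at $x$. In a submersion chart, their common level sets are connected manifolds of dimension $\dim H$. By invariance of domain, each $H$-orbit meets such a level set in an open subset, so the level set lies in a single orbit. These averages therefore descend to a chart on $N_K=G/H\Gamma$. The charts obtained in this way form a smooth atlas for which $\pi_K$ is a submersion. Being proper, $\pi_K$ is a smooth fiber bundle, and $\alpha$ descends to a smooth action.

Since $\ker D\pi_K=F^s\oplus F^u$, we have $T_{\pi_K(x)}N_K=D\pi_K(E^s_a(x))\oplus D\pi_K(E^u_a(x))$. The first summand is uniformly contracted and the second is uniformly expanded. So the splitting depends only on $\pi_K(x)$, and $a$ acts on $N_K$ as an Anosov diffeomorphism. The group $K$ acts through a finite group by the definition of $H_K$. The last assertion is Lemma~\ref{mautner}, applied to the relation $\phi(x)=\phi(y)$.\qed

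\subsection{Proof of Theorem~\ref{A}}
Clearly (i) implies (ii).

Assume (ii) for a subgroup $K$. The given cover is itself finitely covered by $G/\Gamma'$, for some $\rho$-invariant lattice $\Gamma'\subset\Gamma$. A finite-index subgroup of $K$ fixes the image of the base point, so its action is covered by $\rho$. The invariant function lifts to $G/\Gamma'$. By Lemma~\ref{mautner}, the lift is constant on $H_K$-orbits. This gives (iii).

Assume (iii). By Theorem~\ref{B}, a finite-index subgroup $K'$ of $K$ acts trivially on $N_K$, and $\dim N_K\ge1$. Choose $\n$ so that $K'\oplus\ZZ\n$ has finite index in $\ZZ^k$. Then $\pi_K$ is a smooth rank-one factor of this subgroup, which gives (i).

Condition (ii) is invariant under topological conjugacy. Every action $C^1$-close to an Anosov action is Anosov and topologically conjugate to it \cite[Lemma 4.5]{DZ}. Hence both (i) and its negation are open conditions.\qed

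\subsection{Proof of Theorem~\ref{C}}
Let $G_{[\chi]}$ be the subgroup whose Lie algebra is the sum of the $\g_{c\chi}$ with $c>0$. It is the group $V$ in \eqref{split} for a generic $b\in\ker\chi$ and a suitable $a$, so it is regular. The bundles $E^{G_{[\chi]}}$ are independent. Indeed, a shortest linear relation among them would be split by the stable and unstable bundles of an element separating two of the classes involved. By a dimension count, their sum is $TM$.

The group $H_{K_i}$ contains every $G_{[\chi]}$ with $\chi|_{K_i}\ne0$. So $D\pi_{K_i}$ is surjective on the sum of the bundles with $\chi|_{K_i}=0$, and $D\pi_{K_j}$ vanishes on this sum for $j\ne i$. The product map is therefore a proper submersion. Its fibers are locally $R$-orbits, which proves (1).

For (2), fix $V=G_{[\chi]}$ with $b$ as above. We claim that $R\subset G_\approx$. If $H^0_b=G$, this is Lemma~\ref{hyp}. Otherwise, all Lyapunov functionals of $G/H^0_b$ are nonzero multiples of $\chi$. The elements $\n$ with $|\chi(\n)|\le1$ then act on this quotient with bounded eigenvalues and integral characteristic polynomials, so only finitely many such polynomials occur. Hence $\chi(\ZZ^k)$ is discrete, and $K=\ZZ^k\cap\ker\chi$ has rank $k-1$. As $b$ is adapted to $K$, Proposition~\ref{main} gives $R\subset H_K\subset G_\approx$.

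Choose a basis $(Y_i)$ of $\operatorname{Lie}R$ with each $Y_i$ in some $\operatorname{Lie}G_{[\chi]}$. By the claim and Lemmas~\ref{mont} and~\ref{good}(1), the curves $t\mapsto\exp(tY_i)x$ are uniformly smooth. So $Y_i^r\phi$ is bounded for all $\phi\in C^\infty(M)$ and all $r$. The operators $\sum_iY_i^{2r}$ are elliptic on each $R$-orbit with its homogeneous smooth structure. By elliptic regularity, $\phi$ is smooth on that orbit. In other words, $h$ is smooth along it.

By Lemma~\ref{mont}, the differential of this restriction maps $\operatorname{Lie}(R\cap G_{[\chi]})$ injectively into $E^{G_{[\chi]}}$. These bundles are independent, so the restriction is an injective immersion of a compact manifold, and hence an embedding.\qed

\section{Applying the main results to two examples}\label{examples}

In this section, $A\in\mathrm{SL}(2,\ZZ)$ is hyperbolic.

\subsection{The shear action}
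Consider the action on $\TT^2\times\TT^2$ generated by
\[
f_1(x,y)=(Ax,Ay),\qquad f_2(x,y)=(x+Ay,y).
\]
Question 2 of \cite{DZ} asks whether the factor $(x,y)\mapsto y$ is stable. For $K=\langle f_2\rangle$ we have $H_K=R=\RR^2\times\{0\}$. Let $\alpha$ be any smooth Anosov action conjugate to this one by a homeomorphism $h$, for instance a $C^1$-small perturbation. By Theorem~\ref{B}, the sets $h(\TT^2\times\{y\})$ are the fibers of a smooth rank-one factor of $\alpha$, so the answer is yes. By Theorem~\ref{C}, $h$ is also smooth on each torus $\TT^2\times\{y\}$.

The map $h$ need not be smooth on $\TT^4$. Indeed, $(x,y)\mapsto(Ax+\phi(y),Ay)$ commutes with $f_2$ for every smooth $\phi:\TT^2\to\RR^2$. If $\phi(0)=0$ and $D_0\phi=\varepsilon I$ with $\varepsilon\neq0$, its derivative at the origin has nontrivial Jordan blocks.

\subsection{A factor that does not persist}
Let $\alpha_0(m,n)=A^m\times A^m\times A^n$ on $\TT^6$. The projection to the first $\TT^2$ is a rank-one factor. Perturb $A\times A$ to a diffeomorphism $F$ that fixes $0$ and has nonreal stable eigenvalues there. Put $\alpha(m,n)=F^m\times A^n$.

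Suppose that the conjugacy carried the fibers of this projection to smooth submanifolds. Then $F$ would preserve a smooth surface through $0$ on which $0$ is a saddle. This is impossible, because $D_0F$ has no invariant stable line. The factor that survives is the projection to $\TT^4$, which is $\pi_K$ for $K=\{0\}\times\ZZ$.

\end{document}
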